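\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsmath}

\title{Longest Fibers of a General Projection}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newenvironment{definition}[1][Definition]{\begin{trivlist}
\item[\hskip \labelsep {\bfseries #1}]}{\end{trivlist}}
\newenvironment{example}[1][Example]{\begin{trivlist}
\item[\hskip \labelsep {\bfseries #1}]}{\end{trivlist}}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}
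\begin{abstract}
We determine how long a fiber of a general projection of a smooth complex projective $n$-fold to $\PP^{n+c}$ can be when $n$ is large. For every fixed $c\geq 1$, the maximal length has order $2^{\sqrt n}/n^{c/4}$. For $c=1$ it is asymptotic to $\binom{b+1}{\lceil b/2\rceil}$, where $b$ is the largest integer with $b(b+1)\leq n$, and it equals this number when $n=b(b+1)$ is large. Thus the lower bound of Lazarsfeld and Beheshti--Eisenbud is asymptotically sharp, including its constant.
\end{abstract}
\maketitle

\section{Introduction}
Let $X\subset\PP^{N}$ be a smooth irreducible complex projective variety of dimension $n$, and let $c\geq1$ satisfy $n+c\leq N$. A general linear projection restricts to a finite morphism
\[
\pi:X\longrightarrow\PP^{n+c}.
\]
The \emph{corank} of $\pi$ at $x$ is the dimension of the kernel of $d\pi_x$, or equivalently the embedding dimension at $x$ of the fiber through $x$.

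\begin{definition}
Let $L(X,c)$ be the greatest length of a scheme-theoretic fiber of a general projection $X\to\PP^{n+c}$. Let $L(n,c)$ be the supremum of $L(X,c)$ over all $X\subset\PP^N$ of dimension $n$ and all $N\geq n+c$. We write $b=b(n,c)$ for the largest integer such that
\[
b(b+c)\leq n .
\]
\end{definition}

For curves and surfaces these numbers are classical: $L(1,1)=2$ and $L(2,1)=3$. In arbitrary dimension, Mather controlled the number of points of a fiber and their coranks.

\begin{theorem}[{\cite{Mather}; see \cite[Theorem 2.1]{BE}}]
\label{mather}
If a fiber of a general projection $X\to\PP^{n+c}$ has points of coranks $\beta_1,\ldots,\beta_k$, then
\[
\sum_{i=1}^{k}\big(\beta_i(\beta_i+c)+c\big)\leq n+c .
\]
\end{theorem}

In particular, a fiber has at most $n/c+1$ points, each of corank at most $b$. This does not bound its length. Lazarsfeld \cite[Proposition 7.2.17]{Laz} showed for $c=1$ that corank $b$ occurs whenever the embedding is sufficiently positive. Beheshti and Eisenbud \cite[Proposition 2.2]{BE} deduced that
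\begin{equation}
\label{known}
L(n,1)\geq\binom{b+1}{\lceil b/2\rceil}\sim\sqrt{\frac{8}{\pi}}\;\frac{2^{b}}{n^{1/4}} .
\end{equation}
They pointed out in \cite{BE,BE2} that no upper bound in terms of $n$ and $c$ alone was known, and they bounded other invariants of the fibers instead. The closest work on upper bounds is Ran's preprint \cite{Ran}, which states, under numerical hypotheses, an asymptotic bound of order $2^{\sqrt n}$. That bound has the same exponential rate as \eqref{known}, but exceeds it by an unbounded factor. Our proofs do not use it.

We show that \eqref{known} is the true asymptotic value:
\[
L(n,1)=\Big(1+O\big(n^{-1/4}\log^{2}n\big)\Big)\binom{b+1}{\lceil b/2\rceil}.
\]
Moreover, the inequality in \eqref{known} is an equality for all large $n$ of the form $b(b+1)$ (Theorem~\ref{hypersurface}). For every fixed $c\geq1$ we find the order of magnitude (Theorem~\ref{order}):
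\[
L(n,c)\asymp\frac{2^{\sqrt n}}{n^{c/4}} .
\]
The model for a longest fiber is the algebra defined by $b+c$ general quadrics in $b$ variables, whose length we denote by $\ell(b,c)$. We prove that $L(n,c)\sim\ell(b,c)$ when $b$ runs through a set of density one (Theorem~\ref{almostall}). For $c\geq2$ we do not remove the exceptional set, nor do we compute a leading constant for $\ell(b,c)$.

The proof begins by reducing the problem to the quadratic parts of the local equations of a fiber (Lemma~\ref{nilpotent}, Lemma~\ref{transversal}). We must then bound a colength at the general point of an arbitrary invariant family of systems of quadrics, knowing only the codimension of the family. For as many equations as unknowns, questions of this kind go back to Gabrielov and Khovanskii and were studied by Pukhlikov \cite{P1,P2} by specializing within the family. We degenerate a conormal space to a Borel-fixed subspace. This shows that the family contains the direct sum of a large general system and a small system over which we have little control (Lemma~\ref{block}). The small system may have base points, and we use multiplier ideals to show that their contribution is negligible (Lemma~\ref{small}).

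\section{Preliminaries and Lower Bounds}
We work over $\CC$. A property holds for a \emph{very general} point if it holds outside countably many proper closed subsets. The integer $c\geq1$ is fixed, and the constants implicit in $O(\cdot)$ and $\asymp$ depend only on $c$. The maximal ideal of a local ring, or the ideal of the origin in a polynomial ring, is denoted by $\mm$.

\subsection{General projections and generic smoothness}
Let $P$ be the space of linearly independent tuples $l=(l_0,\ldots,l_{n+c})$ of linear forms on $\PP^N$ with no common zero on $X$. Each $l\in P$ defines a projection $\pi_l$. The morphism $X\times P\to\PP^{n+c}\times P$ is finite and $\PP^{n+c}$ is proper, so the greatest fiber length of $\pi_l$ is upper semicontinuous in $l$. Its minimum is $L(X,c)$. Hence an upper bound for a very general $\pi_l$ is an upper bound for $L(X,c)$.

\begin{lemma}
\label{sard}
Let $\varphi:V\to B$ be a morphism of varieties with $B$ smooth and irreducible, and let $Z\subset V$ be constructible. There is a dense open set $B'\subset B$ with the following property. If $z\in Z$ lies over $B'$, then every holomorphic curve germ in $B$ through $\varphi(z)$ lifts to a holomorphic curve germ in $Z$ through $z$.
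\end{lemma}
\begin{proof}
Partition $Z$ into finitely many smooth locally closed subvarieties. By generic smoothness, each of them is smooth, possibly empty, over a dense open set $B'$. Apply the implicit function theorem to the piece containing $z$.
\end{proof}

\subsection{Integral closure and multiplier ideals}
We recall some facts from \cite[Sections 9.2, 9.4 and 9.6]{Laz}. Let $\fa$ be a nonzero ideal on a smooth variety $V$ of dimension $r$. A function $g$ lies in the integral closure $\overline{\fa}$ if and only if $\ord_\gamma g\geq\ord_\gamma\fa$ for all formal arcs $\gamma$. The Brian\c{c}on--Skoda theorem gives $(\overline{\fa})^{r}\subset\fa$. Both statements also hold in the local ring of a point, using the arcs centered there.

Let $\mu:V'\to V$ be a log resolution with $\fa\cO_{V'}=\cO_{V'}(-G)$, and let $K$ be its relative canonical divisor. For an integer $j\geq0$, the multiplier ideal is $\cJ(\fa^j)=\mu_*\cO_{V'}(K-jG)$. It is independent of $\mu$ and increases with $\fa$. It has the following properties.
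\begin{itemize}
\item $R^i\mu_*\cO_{V'}(K-jG)=0$ for $i>0$ (local vanishing).
\item $\cJ(\fa^0)=\cO_V$ and $\overline{\fa}\,\cJ(\fa^j)\subset\cJ(\fa^{j+1})$.
\item $\cJ(\fa^j)\subset\fa^{j-r+1}$ for $j\geq r$ (Skoda's theorem).
\item If $\fa$ is the ideal of a smooth subvariety of codimension $k$, then $\cJ(\fa^j)=\fa^{\max(j-k+1,0)}$.
\end{itemize}
We will use the following consequence of local vanishing. Here $e(\fa)$ is the Hilbert--Samuel multiplicity.

\begin{lemma}
\label{difference}
If $\fa$ is an $\mm$-primary ideal of $S=\CC[x_1,\ldots,x_r]$, then
\[
\dim S/\fa\leq e(\fa)=\sum_{j=0}^{r}(-1)^{r-j}\binom rj\dim S/\cJ(\fa^j).
\]
\end{lemma}
\begin{proof}
The inequality holds because $e(\fa)$ is the colength of a minimal reduction of $\fa S_\mm$. The divisor $G$ lies over the origin, so local vanishing gives
\[
\dim S/\cJ(\fa^j)=\chi\big(\cO_{jG}(K)\big)=\sum_{i=0}^{j-1}\chi\big(\cO_G(K-iG)\big).
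\]
This agrees with a single polynomial in $j$ for all $j\geq0$. Since $\fa^j\subset\cJ(\fa^j)\subset\fa^{j-r+1}$ for large $j$, its leading term is $e(\fa)j^r/r!$. Take the $r$-th finite difference at $0$.
\end{proof}

\subsection{Computation for general quadrics}
\begin{definition}
Let $S=\CC[x_1,\ldots,x_\beta]$, and let $\cQ(\beta,p)=S_2^{\oplus p}$ be the space of systems of $p$ quadratic forms. A subset of $\cQ(\beta,p)$ is \emph{invariant} if it is stable under $\GL_\beta\times\GL_p$. For $q\in\cQ(\beta,p)$ and $D\geq2$, put
\[
\lambda_D(q)=\dim S/\big((q)+\mm^D\big).
\]
This function is invariant and upper semicontinuous. We also put
\[
\ell(\beta,c)=\min_{q\in\cQ(\beta,\beta+c)}\dim S/(q),\qquad u(\beta)=2^{-\beta}\ell(\beta,c).
\]
\end{definition}
The minimum is attained by a general system. Adjoining a variable together with its square doubles the length, so
\begin{equation}
\label{monotone}
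1=u(0)\geq u(1)\geq u(2)\geq\cdots .
\end{equation}

\begin{lemma}
\label{generic}
We have $\ell(\beta,1)=\binom{\beta+1}{\lceil\beta/2\rceil}$. For every fixed $c$, we have $u(\beta)\asymp\beta^{-c/2}$.
\end{lemma}
\begin{proof}
The algebra $\CC[x_1,\ldots,x_p]/(x_1^2,\ldots,x_p^2)$ is the cohomology ring of $(\PP^1)^p$. By the hard Lefschetz theorem, multiplication by $(x_1+\cdots+x_p)^2$ has maximal rank in every degree; this use of the theorem is due to Stanley \cite{Stanley}. The quotient $A^{(p)}$ by this element therefore has Hilbert function
\[
g^{(p)}_j=\left[\binom pj-\binom p{j-2}\right]_+
=\left[\binom{p+1}{j}-\binom{p+1}{j-1}\right]_+
=\binom{p+2}{j}\frac{[p+2-2j]_+}{p+2},
\]
where $[t]_+=\max(t,0)$. Among $p+1$ general quadrics the first $p$ form a regular sequence, so their Hilbert function is at least $g^{(p)}$. Summing the middle expression proves the first assertion.

The last expression, together with the usual moment bounds for the binomial distribution, gives
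\[
\sum_j g^{(p)}_j\,|p+2-2j|^k=O\big(2^pp^{(k-1)/2}\big)\qquad(0\leq k\leq c).
\]
Let $\beta$ be large, and write $\beta=p_1+\cdots+p_c$ with all $p_i\geq\lfloor\beta/c\rfloor$. The algebra $A^{(p_1)}\otimes\cdots\otimes A^{(p_c)}$ is defined by $\beta+c$ quadrics. By the preceding estimate, its Hilbert function $g'$ satisfies
\begin{equation}
\label{moments}
\sum_jg'_j=O\big(2^\beta\beta^{-c/2}\big),\qquad
\sum_jg'_j\big(|\beta-2j|+1\big)^c=O\big(2^\beta\big).
\end{equation}
The first of these is the required upper bound.

For the lower bound, let $q\in\cQ(\beta,\beta+c)$ be general and let $g$ be the Hilbert function of $S/(q)$. Semicontinuity gives $g_j\leq g'_j$ for all $j$. A homogeneous basis of $S/(q)$ lifts to generators of $S/(q_1,\ldots,q_\beta)$ as a module over $\CC[q_{\beta+1},\ldots,q_{\beta+c}]$. In degree $i=\lfloor\beta/2\rfloor$ we obtain, for every $M>0$,
\[
\binom\beta i\leq\sum_{j\leq i}g_j(i-j+1)^{c-1}
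\leq\big(M\sqrt\beta\big)^{c-1}\ell(\beta,c)+\frac1{M\sqrt\beta}\sum_{j\leq i}g'_j(i-j+1)^c .
\]
Here we split the sum according to whether $i-j+1\leq M\sqrt\beta$. The left side has order $2^\beta/\sqrt\beta$. By \eqref{moments}, a sufficiently large constant $M$ makes the last term at most half of the left side. The lower bound follows.
\end{proof}

Terms of higher order cannot bring the length below $\ell(\beta,c)$.

\begin{lemma}
\label{local}
Let $R=\CC[[x_1,\ldots,x_\beta]]$ and $f_1,\ldots,f_{\beta+c}\in\mm^2$. Then $\dim R/(f)\geq\ell(\beta,c)$.
\end{lemma}
\begin{proof}
Put $\ell=\ell(\beta,c)$. By Nakayama's lemma, $\dim R/(f)<\ell$ is equivalent to $\dim R/((f)+\mm^\ell)<\ell$, which is an open condition on the coefficients of $f$. We may therefore assume that the quadratic part $q$ of $f$ is general.

Write $f_i=q_i+\sum_{j\leq k}g_{ijk}x_jx_k$ with $g_{ijk}\in\mm$. Let $B$ be the power series ring in new variables $t_{ijk}$, and set
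\[
A=B[x_1,\ldots,x_\beta]\Big/\Big(q_i+\sum_{j\leq k}t_{ijk}x_jx_k\ :\ 1\leq i\leq\beta+c\Big).
\]
Nakayama's lemma in each degree shows that the $x_j$ are nilpotent in $A$ and that $A$ is generated by $\ell$ elements as a $B$-module. Its generic rank is also $\ell$. Hence $A$ is free of rank $\ell$ over $B$, and is a complete Cohen--Macaulay local ring. The elements $t_{ijk}-g_{ijk}$ agree with the $t_{ijk}$ modulo nilpotents, so they form a system of parameters of the same multiplicity $\ell$. Since $A$ is Cohen--Macaulay, the quotient $A/(t_{ijk}-g_{ijk})\cong R/(f)$ has length $\ell$.
\end{proof}

\begin{example}
The following is an elementary case of Lazarsfeld's construction. Let $X$ be the quadratic Veronese embedding of $\PP^n$, where $\binom{n+1}2\geq c$. A projection is given by $n+c+1$ quadrics, whose Jacobian is an $(n+c+1)\times(n+1)$ matrix of linear forms. The matrices of rank at most $n+1-b$ form a closed cone of codimension $b(b+c)\leq n$, so the Jacobian belongs to this cone at some point of $\PP^n$. The corank at that point is at least $b$. For a general projection it equals $b$, by Theorem~\ref{mather}. The fiber is then locally defined in $b$ variables by $b+c$ equations in $\mm^2$, and Lemma~\ref{local} gives
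\begin{equation}
\label{lower}
L(n,c)\geq\ell(b,c).
\end{equation}
\end{example}

\section{Local Equations of a Fiber of a General Projection}
Put $m=n+c$. Let $l\in P$ and $x\in X$, and renumber so that $l_0(x)\neq0$. Let $R$ be the completed local ring of $X$ at $x$. We fix holomorphic coordinates $z_1,\ldots,z_n$ centered at $x$ and write $\partial_i=\partial/\partial z_i$.

Let $W\subset R$ be the space of functions $l'/l_0$, where $l'$ is a linear form. Then $W$ contains the constants, and $W\cap\mm$ generates $\mm$. Near $x$ the projection is given by $f=(l_1/l_0,\ldots,l_m/l_0)\in W^m$, and the fiber has ideal $I=(f-f(x))$. For every $g\in W^m$, the family $f+sg$ comes from a line through $l$ in the parameter space.

Both lemmas in this section use a device of Mather \cite{Mather}, which also underlies \cite{BE,BE2}. Genericity forces a vector space of small dimension to be stable under multiplication by $W$, so that it is a module.

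\begin{lemma}
\label{nilpotent}
If $l$ is very general, then $\mm^{n(n+c)}\subset I$ at every point $x\in X$.
\end{lemma}
\begin{proof}
For $k\geq1$, let $Z_k$ be the set of pairs $(l,\gamma)$ in which $\gamma:\Spec\CC[t]/(t^k)\to X$ is a morphism and $\pi_l\circ\gamma$ is constant. This is a closed subset of the product of $P$ with a jet scheme of $X$. Choose $l$ in all the open sets that Lemma~\ref{sard} provides for the maps $Z_k\to P$.

Let $\gamma$ be a nonconstant formal arc centered at $x$. Put $k=\ord_\gamma I$ and $\nu=\ord_\gamma\mm$. Both are finite, since $I$ is $\mm$-primary. Given $g\in W^m$, the truncation of $\gamma$ extends to a holomorphic family of jets $\gamma_s$ such that $(f+sg)(\gamma_s(t))$ is independent of $t$ modulo $t^k$. Differentiating at $s=0$, we get
\begin{equation}
\label{arc}
g(\gamma)+df(\gamma)\,\eta\equiv v\pmod{t^k}
\end{equation}
for some $\eta\in\CC[[t]]^n$ and $v\in\CC^m$.

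Since $m>n$, there is a row vector $\xi\in\CC[[t]]^m$ with $\xi\,df(\gamma)=0$ and $\xi(0)\neq0$. Let $E\subset\CC[t]/(t^k)$ be the $\CC$-span of the entries of $\xi$. Then $\dim E\leq m$, and $E$ contains a unit. Multiplying \eqref{arc} by $\xi$ shows that $\xi\,g(\gamma)\in E$ for every $g\in W^m$. Hence $w(\gamma)E\subset E$ for all $w\in W$.

Choose $w\in W\cap\mm$ of order $\nu$ along $\gamma$. It acts nilpotently on $E$, so $w(\gamma)^mE=0$. As $E$ contains a unit, this gives $m\nu\geq k$. Since $\gamma$ was arbitrary, $\mm^m\subset\overline I$. The Brian\c{c}on--Skoda theorem now gives $\mm^{nm}\subset I$.
\end{proof}

\begin{definition}
Suppose that $\pi_l$ has corank $\beta\geq1$ at $x$. Restrict the terms of degree two in $f$ to $\ker df_x$, and project them to $\operatorname{coker}df_x$. The result is a system
\[
q_x\in\cQ(\beta,\beta+c),
\]
well defined up to $\GL_\beta\times\GL_{\beta+c}$, which we call the \emph{quadratic part} at $x$. We write $\lambda(x)=\dim R/I$ for the length of the fiber at $x$.
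\end{definition}

After eliminating $n-\beta$ variables, $R/I$ is presented by $\beta+c$ power series in $\mm^2$ whose terms of degree two form $q_x$. Passing to the associated graded ring and using Lemma~\ref{nilpotent}, we obtain for very general $l$
\begin{equation}
\label{truncate}
\lambda(x)\leq\lambda_D(q_x),\qquad D=n(n+c).
\end{equation}
The next lemma is a form of Mather's transversality theorem for $2$-jets. We include a proof because $Y$ may contain infinitely many orbits.

\begin{lemma}
\label{transversal}
Let $1\leq\beta\leq n$, and let $Y\subset\cQ(\beta,\beta+c)$ be a closed invariant subset with $\beta(\beta+c)+\codim Y>n$. Then a general projection has no point $x$ of corank $\beta$ with $q_x\in Y$.
\end{lemma}
\begin{proof}
Partition $Y$ into finitely many smooth irreducible invariant locally closed subsets, and let $Y^\circ$ be one of them. The set $Z$ of pairs $(l,x)$ of corank $\beta$ with $q_x\in Y^\circ$ is constructible. Suppose that $(l,x)\in Z$ lies over the open set given by Lemma~\ref{sard}. We will show that $\beta(\beta+c)+\codim Y^\circ\leq n$, contrary to the hypothesis.

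Let $J=(R/\mm^3)^m$. Let $\Sigma\subset J$ consist of the jets with zero constant term, corank $\beta$, and quadratic part in $Y^\circ$. Taking the linear term makes $\Sigma$ a fiber bundle over the manifold of $m\times n$ matrices of rank $n-\beta$. Its fiber is the inverse image of $Y^\circ$ under a linear surjection. Hence $\Sigma$ is smooth, and
\begin{equation}
\label{codim}
\codim_J\Sigma=m+\beta(\beta+c)+\codim Y^\circ .
\end{equation}

Let $T\subset J$ be the tangent space of $\Sigma$ at the jet of $f-f(x)$. We claim that $T$ is an $R$-submodule. The set $\Sigma$ is stable under the group generated by coordinate changes fixing $x$ and by $\GL_m(R/\mm^3)$. The tangent space of the orbit of our jet is the submodule
\[
T_0=\sum_{i=1}^n\mm\,\partial_if+IJ .
\]
The group acts transitively on the base of the bundle, so $T=T_0+(T\cap\mm^2J)$. The second summand is annihilated by $\mm$, which proves the claim.

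For $g\in W^m$, lift the line $f+sg$ to a curve in $Z$, with marked point $x(s)$. The $2$-jet of
\[
z\longmapsto(f+sg)(x(s)+z)-(f+sg)(x(s))
\]
lies in $\Sigma$ for all small $s$. Differentiating at $s=0$ shows that the class of $g$ in $J/T$ belongs to the image $E$ of $\CC^m+\sum_i\CC\,\partial_if$.

If $w\in W\cap\mm$, then $w\,\partial_if\in T$ and $w\,\CC^m\subset W^m$. Thus $wE\subset E$. These elements $w$ generate the algebra $R/\mm^3$, so $E$ is a submodule of $J/T$. It contains the image of $\CC^m$, and therefore $E=J/T$. It follows that $\codim_J\Sigma\leq m+n$, and \eqref{codim} gives the desired inequality.
\end{proof}

\section{Systems of Quadrics in a Family of Given Codimension}
We now look for a system of small colength inside a family of which only the codimension is known. The first step separates off most of the variables.

\begin{lemma}
\label{block}
Let $Y\subset\cQ(\beta,\beta+c)$ be irreducible, closed and invariant, of codimension at most $a$. Let $r$ be an integer with $1\leq r\leq\beta$ and $r^3\geq2a$. Let $q''$ be any system of $\beta-r+c$ quadrics in $x_{r+1},\ldots,x_\beta$. Then there is an irreducible closed subset $Y'\subset\cQ(r,r)$ of codimension at most $a$, in the variables $x_1,\ldots,x_r$, such that $(q',q'')\in Y$ for all $q'\in Y'$.
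\end{lemma}
\begin{proof}
Write $\cQ=\cQ(\beta,\beta+c)$ and $\Gamma=\GL_\beta\times\GL_{\beta+c}$. Let $\cQ''\subset\cQ$ be the space of all systems of the form $(0,q'')$. Let $p:\cQ\to\cQ''$ be the projection that sets the first $r$ variables and the first $r$ quadrics equal to zero. It is the limit of a one-parameter subgroup of $\Gamma$, so $p(Y)=Y\cap\cQ''$ is closed. We claim that $p(Y)=\cQ''$. It suffices to find a smooth point of $Y$ at which the differential of $p|_Y$ is surjective.

For $j\leq k$, let $e_{ijk}\in\cQ^*$ be the functional giving the coefficient of $x_jx_k$ in the $i$-th quadric. These functionals form a basis of $\cQ^*$ and have distinct weights under the diagonal torus. The image $F$ of $p^*$ is spanned by those with $i,j,k>r$.

Let $C\subset\cQ^*$ be the conormal space of $Y$ at a smooth point, so that $\dim C\leq a$. Consider the Borel subgroup of $\Gamma$ whose root operators on $\cQ^*$ decrease the indices. By Borel's fixed point theorem, the closure of the orbit $\Gamma\cdot C$ in the Grassmannian contains a subspace $C_0$ fixed by this subgroup. The space $C_0$ is spanned by basis vectors. Since the characteristic is zero, the set of these vectors is closed under decreasing any index.

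If $C_0\cap F\neq0$, then $C_0$ contains some $e_{ijk}$ with $i,j,k>r$. It then contains every basis vector whose indices are all at most $r+1$. This gives
\[
\dim C_0\geq(r+1)\binom{r+2}{2}>\frac{r^3}2\geq a,
\]
which is impossible. Hence $C_0\cap F=0$. This is an open condition, so some translate of $C$ meets $F$ trivially. That translate is the conormal space at another smooth point of $Y$, and the differential of $p|_Y$ is surjective there. The claim is proved.

The affine subspace $\cQ(r,r)\times\{q''\}$ therefore meets $Y$ at $(0,q'')$. Every irreducible component of the intersection has codimension at most $a$ in this subspace. Let $Y'$ be any one of them.
\end{proof}

A regular sequence of $r$ quadrics in $r$ variables has colength $2^r$. However, every member of $Y'$ may have base points, and the base locus may have positive dimension. The next lemma bounds their effect on $\lambda_D$.

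\begin{lemma}
\label{small}
Let $\rho\geq1$, $r\geq2\rho+1$ and $D\geq2$ be integers. Let $Y'\subset\cQ(r,r)$ be irreducible and closed, of codimension at most $\rho^2$. Then a very general $q\in Y'$ satisfies
\[
\lambda_D(q)\leq2^r+(rD)^{6\rho}.
\]
\end{lemma}
\begin{proof}
Let $S=\CC[x_1,\ldots,x_r]$. We establish two properties of $q$ and then apply Lemma~\ref{difference}.

\emph{Step 1: if $y\neq0$ and $q(y)=0$, then $dq(y)$ has rank at least $r-\rho$.}
For $y=(1,0,\ldots,0)$, the equation $q(y)=0$ imposes $r$ conditions. Given these, $dq(y)$ has rank at most $r-1-\rho$ exactly when the same is true of the $r\times(r-1)$ matrix of coefficients of $x_1x_2,\ldots,x_1x_r$. This has further codimension $\rho(\rho+1)$. Letting $[y]$ vary in $\PP^{r-1}$, we see that the systems violating the assertion form a set of codimension at least $\rho(\rho+1)+1>\rho^2$. A general point of $Y'$ avoids it.

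\emph{Step 2: the integral closure of $(q)$ contains a subspace $U\subset S_2$ of codimension at most $\rho^2$.}
Consider all pairs $(\gamma,k)$ with $\gamma\in\CC[[t]]^r$, $\gamma(0)\neq0$, $k\geq1$ and $q(\gamma)\equiv0\pmod{t^k}$. Let $U$ be the space of $w\in S_2$ such that $w(\gamma)\equiv0\pmod{t^k}$ for all these pairs. Every nonzero arc has the form $t^\nu\gamma$ with $\nu\geq0$ and $\gamma(0)\neq0$. By homogeneity and the arc criterion, $U\subset\overline{(q)}$.

Fix one of the pairs $(\gamma,k)$. Euler's identity gives $dq(\gamma)\gamma=2q(\gamma)\equiv0\pmod{t^k}$. Some entry of $\gamma$ is a unit, so modulo $t^k$ one column of the square matrix $dq(\gamma)$ is a combination of the others. Choose a row $\xi\in\CC[[t]]^r$ with $\xi(0)\neq0$ that annihilates those other $r-1$ columns. Then $\xi\,dq(\gamma)\equiv0\pmod{t^k}$.

Apply Lemma~\ref{sard}, for every $k$, to the variety of pairs $(q,\gamma\bmod t^k)$ with $q(\gamma)\equiv0$, over the smooth locus of $Y'$. Since $q$ is very general, each $g\in T_qY'$ satisfies $g(\gamma)+dq(\gamma)\eta\equiv0\pmod{t^k}$ for some $\eta\in\CC[[t]]^r$. Hence
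\begin{equation}
\label{conormal}
\xi\,g(\gamma)\equiv0\pmod{t^k}\qquad\text{for all }g\in T_qY'.
\end{equation}

As $S_2$ is finite dimensional, finitely many of the pairs suffice to define $U$. Choose $v\in\CC^r$ with $\xi(0)v\neq0$ for the corresponding rows $\xi$. By \eqref{conormal}, the space $U$ contains every $w\in S_2$ for which $wv\in T_qY'$. These $w$ form a subspace of codimension at most $\rho^2$.

\emph{Step 3: for all $k,M\geq1$,}
\begin{equation}
\label{powers}
\dim S/\big((U)^k+\mm^M\big)\leq r^{2k-1}M^{2\rho}.
\end{equation}
The left side is $\GL_r$-invariant and upper semicontinuous on the Grassmannian. So it is enough to treat a Borel-fixed subspace $U_0$ in the orbit closure of $U$. Such a subspace is spanned by a set of monomials closed under decreasing indices. If it omitted a quadratic monomial in $x_1,\ldots,x_{r-2\rho}$, it would omit all $\binom{2\rho+2}2>\rho^2$ quadratic monomials in $x_{r-2\rho},\ldots,x_r$. Thus $(U_0)^k\supset(x_1,\ldots,x_{r-2\rho})^{2k}$. There are at most $r^{2k-1}$ monomials of degree less than $2k$ in these variables, and at most $M^{2\rho}$ monomials of degree less than $M$ in the others. This proves \eqref{powers}.

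\emph{Step 4: comparison with $\mm^2$.}
Let $\fa=(q)+\mm^D\subset\mm^2$, and put $\delta_j=\dim\cJ((\mm^2)^j)/\cJ(\fa^j)$. Applying Lemma~\ref{difference} to $\fa$ and to $\mm^2$, we find
\begin{equation}
\label{compare}
\lambda_D(q)\leq e(\fa)\leq2^r+\sum_{j=0}^r\binom rj\delta_j .
\end{equation}

Let $\sigma:V_1\to\mathbb A^r$ be the blowup of the origin, with exceptional divisor $F$. Write $\fa\cO_{V_1}=\fb\cdot\cO_{V_1}(-2F)$. In each standard chart, $\fb$ contains the dehomogenized quadrics. Its zeros are base points of $q$ in $F\cong\PP^{r-1}$. By Step 1, near each such point $\fb$ contains the ideal of a smooth subvariety of codimension $r-\rho$. Therefore $\cJ(\fb^j)=\cO_{V_1}$ for $j\leq j_0:=r-\rho-1$. Computing on a log resolution that dominates $V_1$, we obtain for these $j$
\[
\cJ(\fa^j)=\sigma_*\Big(\cJ(\fb^j)\otimes\cO_{V_1}\big((r-1-2j)F\big)\Big)=\cJ\big((\mm^2)^j\big).
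\]
Thus $\delta_j=0$ for $j\leq j_0$, and $\cJ(\fa^{j_0})=\mm^d$ with $d=r-2\rho-1\geq0$.

Now let $j=j_0+k$ with $1\leq k\leq\rho+1$. Then $\cJ((\mm^2)^j)=\mm^{2k+d}$, and Step 2 gives
\[
\cJ(\fa^j)\supset(\overline{\fa})^k\mm^d\supset(U)^k\mm^d+\mm^{kD+d}
=\mm^{2k+d}\cap\big((U)^k+\mm^{kD+d}\big).
\]
The last equality holds because $(U)^k$ is generated in degree $2k$. Since $kD+d\leq rD$, the estimate \eqref{powers} yields
\[
\delta_j\leq\dim S/\big((U)^k+\mm^{kD+d}\big)\leq r^{2\rho+1}(rD)^{2\rho}\leq(rD)^{5\rho}.
\]
Finally, $\sum_{j=r-\rho}^r\binom rj\leq(r+1)^\rho\leq(rD)^\rho$. Substituting these bounds into \eqref{compare} proves the lemma.
\end{proof}

\section{Maximal Length of a Fiber}
We first combine the preceding lemmas at a single point of a fiber.

\begin{lemma}
\label{point}
Let $\pi:X\to\PP^{n+c}$ be a very general projection, and let $x$ be a point of corank $\beta$. Put $a=n-\beta(\beta+c)$ and $D=n(n+c)$.
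\begin{itemize}
\item[i)] If $a=0$, then $\lambda(x)\leq\ell(\beta,c)$.
\item[ii)] $\lambda(x)\leq2^\beta D^{\lceil(2n)^{1/3}\rceil}$.
\item[iii)] If $\rho\geq1$ and $r$ are integers with $\rho^2\geq a$ and $2\rho+1\leq r\leq\beta$, then
\[
\lambda(x)\leq\ell(\beta-r,c)\big(2^r+(rD)^{6\rho}\big).
\]
\end{itemize}
\end{lemma}
\begin{proof}
If $\beta=0$ then $\lambda(x)=1$, so assume $\beta\geq1$. As $\beta$ and the integer $k$ vary, there are countably many closed invariant sets $\{q\in\cQ(\beta,\beta+c):\lambda_D(q)\geq k\}$. We take $\pi$ general enough for Lemma~\ref{transversal} to hold for all those that satisfy its hypothesis.

By \eqref{truncate}, the set with $k=\lambda(x)$ contains $q_x$. It therefore has an irreducible component $Y$ of codimension at most $a$. This component is invariant because the group is connected. By construction,
\[
\lambda(x)\leq\lambda_D(q)\qquad\text{for every }q\in Y.
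\]
If $a=0$, then $Y$ is the whole space, and i) follows.

Suppose that $1\leq r\leq\beta$ and $r^3\geq2a$. Apply Lemma~\ref{block} with $q''$ general. The algebra defined by $(q',q'')$ is a tensor product, so
\begin{equation}
\label{product}
\lambda(x)\leq\lambda_D(q',q'')\leq\ell(\beta-r,c)\,\lambda_D(q')\qquad\text{for all }q'\in Y'.
\end{equation}
For ii), take $r=\lceil(2n)^{1/3}\rceil$. If $r\leq\beta$, use \eqref{product}, \eqref{monotone} and the trivial bound $\lambda_D(q')\leq D^r$. If $r>\beta$, use $\lambda_D(q_x)\leq D^\beta$. Under the hypotheses of iii) we have $r^3\geq2a$, and the assertion follows from \eqref{product} and Lemma~\ref{small}.
\end{proof}

The remaining loss is measured by the variation of $u$ over a short interval.

\begin{definition}
For large $b$, let
\[
h(b)=\big\lceil\sqrt b\,\log^2b\big\rceil,\qquad\theta(b)=\frac{u(b-h(b))}{u(b)} .
\]
By \eqref{monotone} and Lemma~\ref{generic}, we have $1\leq\theta(b)=O(1)$.
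\end{definition}

\begin{theorem}
\label{main}
For each $c$ there is an integer $b_0$ with the following property. Let $X$ have dimension $n$ with $b=b(n,c)\geq b_0$. Let $Z$ be a nonempty fiber of a very general projection $X\to\PP^{n+c}$, and let $\beta_Z$ be the greatest corank of a point of $Z$. Then
\[
\operatorname{length}Z\leq\Big(2^{\beta_Z-b}+\frac2b\Big)\,\theta(b)\,\ell(b,c).
\]
Consequently,
\begin{equation}
\label{sandwich}
\ell(b,c)\leq L(n,c)\leq\Big(1+\frac2b\Big)\theta(b)\,\ell(b,c).
\end{equation}
\end{theorem}
\begin{proof}
Throughout, $b$ is large in terms of $c$ alone. Since $n<(b+1)(b+1+c)$, we have $n+c\leq2b^2$ and $D=n(n+c)\leq b^5$. Let $x\in Z$ have corank $\beta=b-s$. Then $s\geq0$ by Theorem~\ref{mather}, and
\[
a=n-\beta(\beta+c)<(s+1)(b+1+\beta+c)\leq3(s+1)b .
\]

If $s>b^{3/4}$, then Lemma~\ref{point} ii) gives
\begin{equation}
\label{far}
\log_2\lambda(x)\leq b-b^{3/4}+O\big(b^{2/3}\log b\big).
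\end{equation}
If $s\leq b^{3/4}$, set
\[
\rho=\big\lceil\sqrt{3(s+1)b}\,\big\rceil,\qquad r=\lceil40\rho\log_2b\rceil .
\]
Then $r=O(b^{7/8}\log b)$, so $2\rho+1\leq r\leq\beta$. Moreover $(rD)^{6\rho}\leq b^{36\rho}\leq2^r/b$. Lemma~\ref{point} iii) gives
\begin{equation}
\label{near}
\lambda(x)\leq\Big(1+\frac1b\Big)2^\beta u(\beta-r)\leq2^{b-s+1}.
\end{equation}

Put $s_0=(c+4)\log_2b$. By \eqref{far} and \eqref{near}, every point with $s>s_0$ has $\lambda(x)\leq2^{b+1}b^{-c-4}$. By Theorem~\ref{mather}, the fiber has at most $2b^2$ points. So the points with $s>s_0$ have total length at most
\[
2^{b+2}b^{-c-2}\leq\frac{\ell(b,c)}b,
\]
where the inequality follows from Lemma~\ref{generic}.

Since $2(b-s_0)^2>n+c$, Theorem~\ref{mather} also shows that at most one point of $Z$ has $s\leq s_0$. If there is such a point, its corank is $\beta_Z$, and $s+r=O(\sqrt b\,\log^{3/2}b)$ is at most $h(b)$. By \eqref{near} and \eqref{monotone}, its length is at most
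\[
\Big(1+\frac1b\Big)2^{\beta_Z}u(b-h(b))\leq\Big(2^{\beta_Z-b}+\frac1b\Big)\theta(b)\,\ell(b,c).
\]
Adding the two contributions proves the bound on the length of $Z$. Together with \eqref{lower}, it implies \eqref{sandwich}.
\end{proof}

\begin{corollary}
\label{exact}
If $b$ is sufficiently large and $\theta(b)\leq3/2$, then
\[
L\big(b(b+c),c\big)=\ell(b,c).
\]
\end{corollary}
\begin{proof}
Let $n=b(b+c)$, and let $Z$ be a nonempty fiber of a very general projection. If $\beta_Z=b$, then $Z$ has only one point by Theorem~\ref{mather}, and its length is at most $\ell(b,c)$ by Lemma~\ref{point} i). If $\beta_Z<b$, Theorem~\ref{main} bounds its length by $(3/4+3/b)\,\ell(b,c)<\ell(b,c)$. The reverse inequality is \eqref{lower}.
\end{proof}

We can now prove the results announced in the introduction.

\begin{theorem}
\label{order}
For every $c\geq1$ there are constants $C_1,C_2>0$ such that
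\[
C_1\frac{2^{\sqrt n}}{n^{c/4}}\leq L(n,c)\leq C_2\frac{2^{\sqrt n}}{n^{c/4}}
\]
for all sufficiently large $n$.
\end{theorem}
\begin{proof}
Since $\theta$ is bounded, \eqref{sandwich} and Lemma~\ref{generic} give $L(n,c)\asymp2^bb^{-c/2}$. By its definition, $b=\sqrt n+O(1)$.
\end{proof}

\begin{theorem}
\label{hypersurface}
Let $b$ be the largest integer with $b(b+1)\leq n$. Then, as $n\to\infty$,
\[
L(n,1)=\Big(1+O\big(n^{-1/4}\log^2n\big)\Big)\binom{b+1}{\lceil b/2\rceil}.
\]
If $n=b(b+1)$ and $b$ is sufficiently large, then $L(n,1)=\binom{b+1}{\lceil b/2\rceil}$.
\end{theorem}
\begin{proof}
For $c=1$, Lemma~\ref{generic} and Stirling's formula give
\[
u(b)=\sqrt{\frac8{\pi b}}\,\big(1+O(b^{-1})\big).
\]
Hence $\theta(b)=1+O(h(b)/b)=1+O(b^{-1/2}\log^2b)$. The two assertions follow from \eqref{sandwich} and Corollary~\ref{exact}.
\end{proof}

For $c\geq2$ we have no formula for $u(b)$, but monotonicity alone shows that $\theta(b)$ is close to $1$ for most $b$.

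\begin{theorem}
\label{almostall}
For every $c\geq1$ there is a set $\mathcal B_c\subset\mathbb N$ of density one with the following properties.
\begin{itemize}
\item If $b=b(n,c)\in\mathcal B_c$, then $L(n,c)=\big(1+O(n^{-1/8})\big)\ell(b,c)$.
\item If $b\in\mathcal B_c$, then $L\big(b(b+c),c\big)=\ell(b,c)$.
\end{itemize}
\end{theorem}
\begin{proof}
Let $\mathcal B_c$ be the set of all sufficiently large $b$ with $\theta(b)\leq1+b^{-1/4}$. The two properties follow from \eqref{sandwich} and Corollary~\ref{exact}.

To compute the density, let $B$ be a large integer and put $H=h(2B)$. By \eqref{monotone}, telescoping, and Lemma~\ref{generic},
\[
\sum_{b=B}^{2B}\log\theta(b)\leq\sum_{b=B}^{2B}\log\frac{u(b-H)}{u(b)}\leq H\log\frac{u(B-H)}{u(2B)}=O(H).
\]
All terms on the left are nonnegative. Hence only $O(B^{1/4}H)=O(B^{3/4}\log^2B)$ integers in $[B,2B]$ lie outside $\mathcal B_c$. Summing over dyadic intervals shows that $\mathcal B_c$ has density one.
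\end{proof}

\end{document}
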